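\documentclass[a4paper,11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\de}{\,\mathrm d}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\Oo}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\Ll}{\mathscr L}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Y}{\widehat Y}
\newcommand{\ee}{\mathbf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
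\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
\DeclareMathOperator{\dist}{dist}

\title{Solutions with peaks for Smoluchowski's coagulation equation:\\ universality and chaos in self-similar variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the coarsening described by Smoluchowski's coagulation equation can reproduce any finite-dimensional dynamics. The kernels we consider are homogeneous of degree zero and lie between two positive constants. Given a smooth flow on a compact manifold, we construct an open set of such kernels for which the equation in self-similar variables has an attractor with a cross-section homeomorphic to the manifold. The return map follows the given flow with arbitrary accuracy in the Lipschitz norm. The attractor describes the long-time behaviour of an open set of initial data with finite mass. In particular the scaling hypothesis fails robustly, and coarsening can be chaotic.
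\end{abstract}

\section{Introduction}

The goal of this paper is to find out how complicated the long-time behaviour of a pure coagulation process can be. We study Smoluchowski's equation
\begin{equation}\label{eq:smol}
\partial_tf(x,t)=\frac12\int_0^xK(x-y,y)f(x-y,t)f(y,t)\de y-\int_0^\infty K(x,y)f(x,t)f(y,t)\de y
\end{equation}
for the density $f(x,t)$ of clusters of size $x>0$. Two clusters merge at the rate $K(x,y)$, and the total mass $\int xf\de x$ is conserved. The general theory can be found in \cite{BLL}.

We take $K$ homogeneous of degree zero and bounded above and below by positive constants. The \emph{scaling hypothesis} then predicts that $t^2f(tx,t)$ converges, as $t\to\infty$, to a profile which depends only on the mass. In other words, the rescaled equation, with time $\tau=\ln t$, should have a globally attracting fixed point. This is true for the constant kernel \cite{KP,MP04} and for its small perturbations \cite{CT}. Self-similar profiles are known to exist for large classes of kernels \cite{EMR,FL}.

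Our main result (Theorem~\ref{thm:main}) says that, away from the perturbative regime, the rescaled dynamics can be essentially arbitrary. Let $X$ be any smooth vector field on a compact connected manifold $\M$, and let $\lambda>0$. We find an open set of kernels for which the rescaled equation, at unit mass, has a compact attractor with a cross-section homeomorphic to $\M$. Its return map $\Psi$ satisfies, for some large $N$,
\begin{equation}\label{eq:intro}
\big\|\Psi^n-e^{(n/N)X}\big\|_{\rm Lip}\le\lambda,\qquad n=0,\dots,N.
\end{equation}
Each solution starting near the attractor is asymptotic to a solution on it. So there are attractors of every dimension which contain no self-similar solution. If $X$ generates an Anosov flow, the attractor has positive topological entropy and all its orbits are unstable (Corollary~\ref{cor:chaos}). The kernel can be a polynomial in $xy/(x+y)^2$, and the data can be supported on finitely many integers.

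The solutions are concentrated in peaks. For a kernel supported near the diagonal, a distribution carried by a dyadic family $\{2^jn\}_{j\in\Z}$ stays on that family, and families in general position ignore each other. We couple finitely many families by switching on the kernel, with a small amplitude, near selected size ratios. The masses of the families then obey a slow averaged equation. A homogeneous kernel sees only ratios, so it cannot address a single pair of families in an obvious way. An arithmetic choice of the sizes overcomes this and lets us prescribe the averaged equation. The analytic work is to show that the infinitely many remaining degrees of freedom are slaved to the masses, also when the kernel is strictly positive.

Our starting point is the work of Bonacini, Niethammer and Vel\'azquez \cite{BNV1,BNV2}. They proved the stability of stationary solutions with dyadic peaks for a near-diagonal kernel in the presence of fragmentation, and they proposed to extend the analysis to pure coagulation, where such solutions are periodic in self-similar variables. We borrow from them the idea of measuring concentration by a variance. The tendency to form peaks had been observed formally and numerically in \cite{HNV}. For the singular diagonal kernel, Leyvraz \cite{Ley} constructed the profile that we use, and Lauren\c{c}ot, Niethammer and Vel\'azquez \cite{LNV} proved convergence to periodic behaviour. Oscillations have also been found in models with a source or with break-up \cite{Ball,PV}. Menon and Pego \cite{MP08} discovered chaos in the scaling dynamics of the solvable kernels. There it is inherited from heavy tails of the initial data, and it disappears when the relevant moment is finite. We know of no earlier example of chaos for \eqref{eq:smol} with rapidly decaying data.

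The realization of prescribed dynamics has a long history for parabolic and fluid equations, see \cite{Pol,Vak,Tao,TdL}. The passage through quadratic systems and normally hyperbolic manifolds in Section~\ref{sect:peaks} comes from that literature.

The kernels we construct are designed for the purpose, and we treat only homogeneity zero. The result says nothing about particular physical kernels. It does show that positivity, smoothness, boundedness and homogeneity together are not enough for a general theory of convergence, even to periodic or quasi-periodic regimes.

\medskip
\noindent\textbf{Structure of the paper.} Section~\ref{sect:setting} introduces the class of kernels and the rescaled equation. In Section~\ref{sect:peaks} we derive the averaged equation for the masses and show that it is universal. In Section~\ref{sect:kernel} we define the kernel and a class of concentrated measures. Section~\ref{sect:linear} contains two results on the linearized problem, which are proved in Appendix~\ref{sect:app}. The main theorem is stated and proved in Section~\ref{sect:main}.

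\section{Assumptions, weak formulation and self-similar variables}\label{sect:setting}

All our kernels have the form
\begin{equation}\label{eq:K}
K(x,y)=k(\mathfrak r),\qquad \mathfrak r=\frac{xy}{(x+y)^2},\qquad k\in C^2([0,\tfrac14]),\quad k>0 .
\end{equation}
We write $\la g,\vp\ra=\int\vp\de g$ and $M_j=\la g,x^j\ra$. The phase space $\mathcal P$ consists of the positive measures on $(0,\infty)$ with $M_1=1$ and $M_0+M_2<\infty$. It carries the topology of convergence against continuous functions with $|\vp|\le C(1+x^2)$, and we fix a compatible metric $\dist$. Set
\[
\Delta\vp(x,y)=\vp(x+y)-\vp(x)-\vp(y),\qquad Q(g;\vp)=\frac12\iint K\,\Delta\vp\;g(\mathrm dx)g(\mathrm dy).
\]
The weak form of \eqref{eq:smol} is $\frac{\mathrm d}{\mathrm dt}\la f,\vp\ra=Q(f;\vp)$. As $K$ is bounded, this is an ordinary differential equation in the norm $\int(1+x^2)|f|$. It has a unique global solution in $\mathcal P$, it has backward uniqueness, and the solution depends continuously on the datum in $\mathcal P$ (see \cite{BLL}).

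We define the rescaled semiflow $g(\tau)=S_\tau f(0)$ by $\la g(\tau),\vp\ra=e^\tau\la f(e^\tau-1),\vp(e^{-\tau}\cdot)\ra$. It satisfies
\begin{equation}\label{eq:resc}
\frac{\mathrm d}{\mathrm d\tau}\la g,\vp\ra=\la g,\vp-x\vp'\ra+Q(g;\vp),
\end{equation}
and its fixed points are the self-similar profiles.

We record three inequalities. The function $\vp_R=x^3/(R+x)$ satisfies $\vp_R-x\vp_R'\le-\vp_R$ and $0\le\vp_R''\le6x/R$. Hence
\begin{equation}\label{eq:large}
\frac{\mathrm dM_2}{\mathrm d\tau}\le-M_2+\sup K,\qquad
\frac{\mathrm d}{\mathrm d\tau}\la g,\vp_R\ra\le-\la g,\vp_R\ra+\frac{CM_2}R .
\end{equation}
Next let $\vp\ge0$ be nonincreasing with $-x\vp'\le\vp$, so that $\Delta\vp\le-\vp(\min\{x,y\})$. If $\int_{y>x}K(x,y)g(\mathrm dy)\ge3$ for all $x\le\eta$, then
\begin{equation}\label{eq:small}
\frac{\mathrm d}{\mathrm d\tau}\la g,\vp\ra\le-\la g,\vp\ra+3\int_{x>\eta}\vp\de g .
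\end{equation}

\section{Solutions with peaks and reaction networks}\label{sect:peaks}

\subsection{The averaged equation}
By \cite{Ley} (see \cite[Section~2]{LNV}) there is a decreasing function $Y$ on $(0,\infty)$ with
\begin{equation}\label{eq:Y}
-xY'=Y-Y^2+\tfrac12Y(x/2)^2,\quad Y(0^+)=2,\quad 0<Y\le Ce^{-x/C},\quad \sum_{j\in\Z}2^jx\,Y(2^jx)=1 .
\end{equation}
By the equation, $(x\partial_x)^jY$ tends to zero at the origin and decays exponentially at infinity, for every $j\ge1$. For a kernel which equals one on the diagonal and vanishes at all other dyadic ratios, the measure $\sum_sY(s/m)\delta_s$, with $s\in e^{-\tau}2^\Z n$, solves \eqref{eq:resc} and has mass $m$. The interaction of two such solutions is governed by
\[
H(u,u')=\frac1{\ln2}\int_0^\infty Y(t/u)Y(t/u')\de t .
\]
This function is smooth, positive, symmetric and homogeneous of degree one. We have $\partial_1H(1,1)=\frac12H(1,1)$, $\partial_1\partial_2H(1,1)=\frac1{\ln2}\int t^2Y'^2$ and $\int Y=\ln2$. Therefore
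\begin{equation}\label{eq:H}
\partial_1H(u,u)>0,\qquad\partial_1\partial_2H(u,u)>0,\qquad H(u,\Lambda u')\to2u\ \text{ in }C^\infty_{\rm loc}\text{ as }\Lambda\to\infty .
\end{equation}

\begin{definition}\label{def:net}
A \emph{class} is a set $[n]=2^\Z n$ with $n\in\N$. A \emph{network} consists of a finite set $\Sigma$ of classes, with union $\Gamma$, and of a finite set of \emph{reactions} $(n,n')\in\Gamma^2$ with rates $\kappa(n,n')>0$. The reactions are distinct up to order and to multiplication by powers of two. For each of them we require that $[n]\ne[n']$, that $n+n'\in\Gamma$, and that
\begin{equation}\label{eq:adm}
s,s'\in\Gamma,\quad s/s'=n/n'\qquad\Longrightarrow\qquad(s,s')=2^j(n,n')\ \text{ for some }j\in\Z .
\end{equation}
\end{definition}

Let $(\ee_\sigma)$ be the standard basis of $\R^\Sigma$, and let $\ee(n,n')=(n+n')\ee_{[n+n']}-n\ee_{[n]}-n'\ee_{[n']}$. For $m$ in the open simplex $\{m_\sigma>0,\ \sum m_\sigma=1\}$ we define the fluxes and the vector field
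\[
J(n,n')=\kappa(n,n')\sum_{t\in e^{-\theta}2^\Z}t\,Y\Big(\frac{tn}{m_{[n]}}\Big)Y\Big(\frac{tn'}{m_{[n']}}\Big),\qquad V(\theta,m)=\sum_{(n,n')}J(n,n')\,\ee(n,n').
\]
Let $G(\theta,m)$ be the forward generator of the following Markov chain on $\Sigma$. For each reaction, $[n]$ jumps to $[n+n']$ at rate $nJ/m_{[n]}$, and $[n']$ jumps to $[n+n']$ at rate $n'J/m_{[n']}$.

Both $V$ and $G$ are smooth and $\ln2$-periodic in $\theta$. Their means $V(m)$ and $G(m)$ are obtained by replacing $J$ with
\begin{equation}\label{eq:J}
\kappa(n,n')\,H\big(m_{[n]}/n,\;m_{[n']}/n'\big).
\end{equation}
We denote by $\Phi_t$ the flow of $V(m)$ on the simplex.

\subsection{Universality of the averaged equation}

\begin{proposition}\label{prop:net}
Let $X$ be a smooth vector field on a compact manifold $\M$ without boundary. There are a network, a number $\mu>0$ and a $C^2$ embedding $\iota$ of $\M$ in the open simplex with the following properties.
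\begin{itemize}
\item[(a)] $\M'=\iota(\M)$ is invariant under $\Phi_t$, and $\iota^*V$ is as close to $X$ in $C^1$ as we wish.
\item[(b)] Along $\M'$ there is a continuous invariant splitting $T\M'\oplus E^s$ of the tangent space of the simplex, with $\|D\Phi_{\pm t}|_{T\M'}\|\le Ce^{\mu t}$ and $\|D\Phi_t|_{E^s}\|\le Ce^{-3\mu t}$ for $t\ge0$.
\item[(c)] There is a compact neighbourhood $\Oo$ of $\M'$ such that, for every continuous path $m(t)\in\Oo$, the solutions of $\dot P=G(m(t))P$ with $\sum P_\sigma=0$ satisfy $|P(t)|\le Ce^{-3\mu t}|P(0)|$.
\end{itemize}
\end{proposition}

We need an elementary lemma.

\begin{lemma}\label{lem:walk}
For every $d$ there is $L_0$ with the following property. Suppose that $B\subset\Z$ contains fewer than $d$ of any $L_0$ consecutive integers. Then any two integers outside $B$ at distance at least $L_0$ are joined by an increasing path which avoids $B$ and whose steps are powers of two.
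\end{lemma}

\begin{proof}
Call a positive integer less than $L_0$ \emph{rich} if it has at least $d$ binary digits equal to one. Two points outside $B$ whose distance is rich can be joined. Indeed, the cyclic orderings of the binary digits give at least $d$ paths with disjoint interiors, and one of them avoids $B$.

If $L_0$ is large, fewer than $L_0/100$ positive integers less than $L_0$ fail to be rich. We can therefore advance outside $B$, by rich amounts at most $L_0/4$, until the remaining distance lies in $[L_0/4,L_0/2]$. By the same count, this distance splits into two rich parts at a point outside $B$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:net}]
Fix a small open $C^1$-neighbourhood of $X$, and $\mu>0$ such that $\|De^{tX'}\|\le e^{\mu|t|}$ for all $X'$ in it. We say that a vector field \emph{carries} $X$ if it has an invariant $C^2$ copy of $\M$, on which it restricts to an element of this neighbourhood, and if the linearized flow on the normal bundle decays at a rate larger than $3\mu$. The copy is then $2$-normally hyperbolic. So it has the splitting in (b), and it persists as a $C^2$-close invariant manifold under $C^2$-small perturbations of the field \cite{Fen71,HPS}. Thus carrying $X$ is an open property.

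\step{Step 1: a quadratic field.} Embed $\M$ in a Euclidean space, extend $X$ with a strong contraction in the normal directions, and approximate. This gives a polynomial field, of degree $q$ say, which carries $X$.

Introduce a variable $z_\alpha$ for each monomial $x^\alpha$ with $1\le|\alpha|\le q$. The derivative of $x^\alpha$ along the field is a quadratic polynomial in these monomials, and we take this polynomial as $\dot z_\alpha$. For $|\alpha|\ge2$ we add the term $-\Lambda(z_\alpha-z_{e_i}z_{\alpha-e_i})$, where $\alpha_i>0$. The graph $\{z_\alpha=x^\alpha\}$ is invariant. On its normal bundle the added terms act by a triangular matrix with diagonal $-\Lambda$. For large $\Lambda$ we obtain a quadratic field $\dot z=B(z,z)$ on some $\R^{d/4}$ which carries $X$. Here $B$ is affine in each argument.

\step{Step 2: fields generated by $H$.} By Dirichlet's theorem there are primes $a_1<\dots<a_d$ with $a_1>\max\{2^d,L_0\}$ and $a_j\equiv1 \pmod{4a_1\cdots a_{j-1}}$. On the simplex in $\R^d$ put $H_{ij}=H(m_i/a_i,m_j/a_j)$. We claim that some field
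\begin{equation}\label{eq:V0}
V_0(m)=\sum_{i<j}H_{ij}(m)\,\mathbf v_{ij},\qquad\mathbf v_{ij}\in\R^d\text{ with zero sum},
\end{equation}
carries $X$.

Write $m_i/a_i=u_*+\rho\xi_i$, where $u_*=1/\sum a_i$ and $\xi$ lies in the hyperplane $\sum a_i\xi_i=0$. Let $i,j,l,l'$ be distinct. By \eqref{eq:H}, as $\rho\to0$ the functions
\[
H_{ij},\qquad\rho^{-1}(H_{il}-H_{jl}),\qquad\rho^{-2}(H_{il}-H_{jl}-H_{il'}+H_{jl'})
\]
converge in $C^\infty_{\rm loc}$ to positive multiples of $1$, $\xi_i-\xi_j$ and $(\xi_i-\xi_j)(\xi_l-\xi_{l'})$. The differences $\xi_i-\xi_j$ span all linear functions on the hyperplane.

Set $z_j(\xi)=\xi_{4j}-\xi_{4j-1}$ and $\tilde z_j(\xi)=\xi_{4j-2}-\xi_{4j-3}$. Choose a linear map $I$ from $\R^{d/4}$ to the hyperplane with $z\circ I=\tilde z\circ I=\mathrm{id}$. For large $\Lambda$ the field
\[
\dot\xi=IB\big(z(\xi),\tilde z(\xi)\big)-\Lambda\big(\xi-Iz(\xi)\big)
\]
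carries $X$ inside the range of $I$. Its components are combinations of the limits above, so it is a limit of fields \eqref{eq:V0} written in the variable $\xi$. The claim follows by openness.

\step{Step 3: the reactions.} Call the classes $[a_i]$ \emph{primary}, and call an integer \emph{good} if no $a_i$ divides it. The numbers $a_i+a_j$, $i<j$, are good and lie in distinct classes. We include the reactions $(a_i,a_j)$.

For each $\gamma=(i,j,l,l')$ with $i<j$ and $l\ne l'$ we add, in turn, a chain of reactions from $[a_i+a_j]$ to $[a_{l'}]$ which consumes mostly $a_l$. Choose exponents $1\ll L_\gamma\ll L'_\gamma$ such that
\[
x_0=2^{L_\gamma}(a_i+a_j)+a_{l'}\qquad\text{and}\qquad x_2=2^{L_\gamma'}a_{l'}-a_l
\]
are good, and such that $x_0$ exceeds all the integers used so far. This is possible: the primes exceed $2^d$, so each of them excludes at most one of $d$ consecutive exponents, and $a_{l'}$ excludes none.

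Choose an odd $x_1\ge x_0+2a_{l'}L_0$ which is congruent to $x_0$ modulo $a_{l'}$, to $x_2$ modulo $a_l$, and to $1$ modulo the other primes. It can be bounded independently of $L'_\gamma$. By Lemma~\ref{lem:walk} we can go from $x_0$ to $x_1$ by steps $2^ha_{l'}$, and then to $x_2$ by steps $2^ha_l$, always with $h\ge1$ and through good odd numbers. The chain consists of the reaction $(2^{L_\gamma}(a_i+a_j),a_{l'})$, of the reactions (position, step) along this path, and of $(x_2,a_l)$.

Let $\Sigma$ be the set of all classes that occur. The non-primary ones will be called \emph{intermediate}. They are represented by good numbers, and those created along the chains are distinct because they are represented by distinct odd numbers. In every reaction $n'\in[a_h]$ for some $h$, while $a_h\nmid n$. If $s/s'=n/n'$ with $s,s'\in\Gamma$, then $a_h$ must divide the odd part of $s'$. This forces $s'\in[a_h]$, and \eqref{eq:adm} follows.

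Let $\mathbf u_\gamma$ be $2^{L_\gamma}\ee(a_i,a_j)$ plus the sum of the vectors $\ee(n,n')$ along the chain. Its intermediate components cancel, and
\[
\mathbf u_\gamma=2^{L'_\gamma}a_{l'}(\ee_{[a_{l'}]}-\ee_{[a_l]})+O(1)\qquad\text{as }L'_\gamma\to\infty .
\]
So we can ensure that, for each $(i,j)$, the origin is interior to the convex hull of the $\mathbf u_\gamma$ in the zero-sum subspace of $\R^d$. Consequently
\[
\mathbf v_{ij}=\sum_{l\neq l'}\vartheta_\gamma\mathbf u_\gamma,\qquad\vartheta_\gamma=\Lambda_1\vartheta^0_\gamma+\vartheta^1_\gamma ,
\]
with fixed $\vartheta^0_\gamma>0$ and $\vartheta^1_\gamma$, and with $\Lambda_1$ as large as we like.

\step{Step 4: the rates.} We give the rate $\sum_{l\ne l'}2^{L_\gamma}\vartheta_\gamma$ to $(a_i,a_j)$, the rate $\Lambda2^{L_\gamma}\vartheta_\gamma$ to the first reaction of the chain $\gamma$, and the rate $\Lambda$ to all the others. For intermediate classes write $m_\sigma=z_\sigma/\Lambda$. By \eqref{eq:H}, the flux \eqref{eq:J} of a reaction with rate $\Lambda\hat\kappa$ is
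\[
\hat\kappa\,H(z_{[n]}/n,\Lambda m_{[n']}/n')\to2\hat\kappa z_{[n]}/n\qquad\text{in }C^\infty_{\rm loc}\text{ as }\Lambda\to\infty .
\]
Thus $\dot m=V(m)$ is a slow--fast system. In the limit, the fast equation for $z$ is affine and triangular with negative diagonal. Its equilibrium is positive, and there every reaction of the chain $\gamma$ has flux $\vartheta_\gamma H_{ij}$. The limiting slow equation is therefore $\dot m=V_0(m)$.

By Fenichel's theorem \cite{Fen79}, for large $\Lambda$ there is a slow manifold which attracts at a rate of order $\Lambda$, and the field on it converges to $V_0$ in $C^2_{\rm loc}$. Hence $V$ carries $X$, which gives (a) and (b).

It remains to prove (c). Near $\M'$ the jump rates of $G(m)$ out of a primary class are comparable with $\Lambda_1$. The rates out of an intermediate class are comparable with each other, and are at least of order $\Lambda\ge\Lambda_1$. The constants here do not depend on $\Lambda_1$ or $\Lambda$. From every class there is a path to $[a_1]$. So the chain is at $[a_1]$ after time $1/\Lambda_1$ with a probability which is bounded below, whatever its starting point. Zero-sum solutions therefore decay at a rate of order $\Lambda_1$. We choose first $\Lambda_1$ and then $\Lambda$.
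\end{proof}

From now on the network and $\Oo$ are fixed. We also fix a compact neighbourhood $\Oo_0$ of $\M'$ whose forward orbit lies in the interior of $\Oo$ and converges uniformly to $\M'$.

\section{The kernel and the class of concentrated measures}\label{sect:kernel}

\subsection{The kernel}
The set $\{\ln(s/s'):s,s'\in\Gamma\}$ is finite modulo $\ln2$. Let $\delta_0>0$ be such that its points are at least $100\delta_0$ apart. Let $\psi\in C_c^\infty(-2,2)$ be even, with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$. We set
\[
K_0=\psi\Big(\frac{\ln(x/y)}{5\delta_0}\Big),\qquad K_1=\sum_{(n,n')}\kappa(n,n')\sum_\pm\psi\Big(\frac{\ln(x/y)\pm\ln(n/n')}{5\delta_0}\Big).
\]

Let $m_-$ be the smallest coordinate of a point of $\Oo$, and let $\underline c(R)=\frac12Y(R/m_-)$. We choose, in this order:
\begin{itemize}
\item $s_0\in(0,1)$ with $Y(s_0/m_-)\ge15/8$;
\item $A\ge4/\underline c(6)$ with $A\ge\sum_{s\in\Gamma}s^2Y(s)$, and $C_1=48A$;
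\item $\alpha_0=A\,\underline c(64C_1)$ and $b=\min\{\alpha_0/2,1/20\}$.
\end{itemize}
The only remaining parameter is $\eta\to0$. We put
\[
\e=\eta^{b/10},\qquad\ell=\ln(1/\eta),\qquad K_*=K_0+\e K_1,\qquad K_a(x,y)=A\,\psi(\mathfrak r/\eta)\mathbf 1_{\{x<y\}} .
\]
On the support of $K_a$ we have $x\le3\eta y$. This part of the kernel removes very small clusters. The sum $K_*+K_a(x,y)+K_a(y,x)$ is a smooth function $k_\eta\ge0$ of $\mathfrak r$. Our kernels form the nonempty open set
\begin{equation}\label{eq:class}
\mathcal K_\eta=\big\{k\in C^2([0,\tfrac14]):\ k>0,\ \|k-k_\eta\|_{C^2}<\eta^4\big\},
\end{equation}
and we write $K_2=(k-k_\eta)(\mathfrak r)$. Constants implied by $\lesssim$ and $O(\cdot)$ do not depend on $\eta$ or on $k\in\mathcal K_\eta$. The symbol $o(1)$ refers to $\eta\to0$.

\subsection{Concentrated measures}
We use the weights
\[
w(x)=\max\{\eta,x\}^{1-b}+x^2,\qquad v(x)=\eta^{-2b}\big(\max\{\eta,x\}^{1+b}+x^2\big).
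\]
The function $v/x^2$ is nonincreasing, and
\begin{equation}\label{eq:weights}
\eta^{1-b}\le w\le v\lesssim\eta^{-2b}w,\qquad v\lesssim\eta^{b-1}w^2,\qquad v-xv'\le\begin{cases}v&x<\eta,\\-bv&x>\eta.\end{cases}
\end{equation}

The points $s\in\Gamma_\theta=e^{-\theta}\Gamma$ are called \emph{sites}, and each of them belongs to a class $\sigma$. The \emph{core} of $s$ is $\{|x/s-1|\le\delta_0\}$. We put
\[
\psi_s(x)=\psi\Big(\frac{x/s-1}{\delta_0}\Big),\qquad\zeta_\theta(x)=\sum_s(x-s)\psi_s(x),\qquad\varrho(x)=\frac1x\min_s|x-s| .
\]
For a sequence $u$ indexed by the sites we set $\|u\|=\sum_sw(s)|u_s|$ and $\mm_\sigma(u)=\sum_{s\text{ in }\sigma}su_s$. To a measure $g$ we associate the sizes and the first moments of its peaks,
\[
c_s=\la g,\psi_s\ra,\qquad p_s=\la g,(x/s-1)\psi_s\ra .
\]
Let $m$ be the orthogonal projection of $\mm(c)$ on the hyperplane $\sum m_\sigma=1$, and let
\[
\Y_s(m)=\frac s{s+\eta}\,Y(s/m_\sigma),\qquad u=c-\Y(m),\qquad\alpha(x)=\int K_a(x,y)g(\mathrm dy).
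\]

The variance is $Z=\la g,\Omega\ra$, where $\Omega(x)=\sum_sv(s)\Omega_\sigma(x/s)$. The functions $\Omega_\sigma\ge0$ are fixed and smooth. We require that $\Omega_\sigma(x/s)=(x/s-1)^2$ for $|x/s-1|\le30\delta_0$, that it is supported between the two neighbouring sites and vanishes in their $30\delta_0$-zones, and that $\Omega>0$ off $\Gamma_\theta$. Then $\Omega$ is comparable with $v\varrho^2$.

\begin{definition}
The set $\W_\theta$ consists of the measures $g\in\mathcal P$ such that $\la g,\zeta_\theta\ra=\sum_ssp_s=0$ and
\begin{align}
&M_0\le\ell^2,\qquad M_2\le A+2,\qquad\Big\la g,\frac{\eta^{3/2}}{\eta^{3/2}+x}\Big\ra\le\eta^{1/3},\tag{W1}\\
&c_s\le3\ \text{ for all }s,\qquad c_s\ge\tfrac74-(C_1\eta/s)^{1/2}\ \text{ for }s\le s_0,\tag{W2}\\
&Z\le\eta^{1+b/2},\tag{W3}\\
&m\in\Oo,\qquad\|u\|\le\e^{1/2},\qquad\|p\|\le\eta^{1-b/8}.\tag{W4}
\end{align}
We let $\U=\{g\in\W_0:\ m\in\Oo_0,\ \|u\|\le\e^{3/4},\ \|p\|\le\eta^{1-b/9}\}$.
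\end{definition}

These sets are closed in $\mathcal P$, and $\W_\theta$ is $\ln 2$-periodic in $\theta$.

\begin{lemma}\label{lem:basic}
Let $g\in\W_\theta$ with $\eta$ small. Then $c_s\ge3/2$ for $16C_1\eta\le s\le s_0$, and $c_s\ge\underline c(R)$ for $s\in[1/R,R]$ with $R$ fixed. Moreover
\begin{gather}
g([x,2x])\lesssim1,\quad\la g,w\ra\lesssim1,\quad\la g,\varrho^2\ra\lesssim\eta^{3b/2},\quad\la g,w\varrho^2\ra\lesssim\eta,\quad\la g,w\varrho\ra\lesssim\eta^{1/2},\label{eq:b1}\\
\la g,v(\varrho+\eta)\ra\lesssim\eta^{1/2-b},\qquad\int_{[x,2x]}\varrho\de g\lesssim\eta^{3b/4}\,\frac{w(x)}{v(x)},\label{eq:b2}\\
\alpha\ge4\ \text{ on }(0,2\eta],\qquad\alpha\ge\alpha_0\ \text{ on }(0,16C_1\eta],\label{eq:b3}\\
\alpha\le3A\eta/x,\qquad\alpha\lesssim\ell^2,\qquad x|\alpha'|+x^2|\alpha''|\lesssim\min\{1,\eta/x\}.\label{eq:b4}
\end{gather}
Finally, $g$ determines $\theta$ modulo $\ln2$.
\end{lemma}

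\begin{proof}
The lower bounds on $c_s$ follow from (W2) and (W4). By (W3) and $v\ge\eta^{1-b}$ we have $\la g,\varrho^2\ra\lesssim\eta^{3b/2}$. Outside the cores $\varrho\gtrsim1$, so (W2) gives $g([x,2x])\lesssim1$. With (W1) this bounds $\la g,w\ra$. The other estimates in \eqref{eq:b1}--\eqref{eq:b2} follow from (W3), \eqref{eq:weights} and the Cauchy--Schwarz inequality.

Since $K_a=A$ for $y\ge x/\eta$, we obtain \eqref{eq:b3} from a site in $[3,6]$ and a site in $[32C_1,64C_1]$. For \eqref{eq:b4} we use $M_1=1$, and the fact that $\partial_xK_a$ is supported in $\eta y\le x\le3\eta y$.

Suppose that also $g\in\W_{\theta'}$. Each site of $\Gamma_\theta$ in $[1,2)$ carries a definite weight within distance $o(1)$, so it is within $o(1)$ of $\Gamma_{\theta'}$. A dilation which maps $\Gamma$ into itself is rational and has a power in $2^\Z$, so it lies in $2^\Z$. Hence $\theta'-\theta=o(1)$ modulo $\ln2$. On this range $\partial_\theta\la g,\zeta_\theta\ra=\la g,x\zeta_\theta'-\zeta_\theta\ra=1+o(1)$, and therefore $\theta'=\theta$.
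\end{proof}

\subsection{Evolution of the peaks}
Along a solution we determine $\theta$ from the constraint $\la g,\zeta_\theta\ra=0$, by the implicit function theorem. We use it as the time variable, with $\mathrm d\tau=(1+\beta)\de\theta$. A dot denotes $\mathrm d/\mathrm d\theta$ along the moving sites, $\dot s=-s$. Differentiating the constraint gives
\begin{equation}\label{eq:beta}
\beta\,\la g,x\zeta_\theta'-\zeta_\theta\ra=(1+\beta)\,Q(g;\zeta_\theta).
\end{equation}
For $\vp=\psi_s$ and $\vp=(x/s-1)\psi_s$ we have $\partial_\theta\vp=x\vp'$, so that
\begin{equation}\label{eq:test}
\frac{\mathrm d}{\mathrm d\theta}\la g,\vp\ra=\la g,\vp\ra+Q(g;\vp)+\beta\big(\la g,\vp-x\vp'\ra+Q(g;\vp)\big).
\end{equation}

For a sequence of rates $r$ we define
\[
(\Ll_ru)_s=u_s-r_su_s+\tfrac12r_{s/2}u_{s/2}-\alpha(s)u_s .
\]
The network acts through two more operators. For each pair of sites $(s,s')$ proportional to a reaction with rate $\kappa$, the quadratic operator $\mathscr C(c)$ removes $\kappa c_sc_{s'}$ from both $s$ and $s'$, and adds it to $s+s'$. The linear operator $\mathscr B(c)$ transfers the quantity $sp_s$ from $s$ to $s+s'$ at rate $\kappa c_{s'}$, and symmetrically for $s'$. On bounded sequences $c$, the first is Lipschitz and the second is bounded for the norm $\|\cdot\|$.

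\begin{lemma}\label{lem:eqs}
As long as $g(\theta)\in\W_\theta$ we have $|\beta|\lesssim\eta\ell^2$ and
\begin{align}
\dot c&=\Ll_cc+\e\mathscr C(c)+E,&&\sup_s|E_s|\lesssim\eta^{3b/4},\quad\|E\|\lesssim\eta^{1/2},\label{eq:c}\\
\dot p&=\Ll_cp+\e\mathscr B(c)p+E^*,&&\|E^*\|\lesssim\eta\ell^4,\label{eq:p}\\
\dot m&=\e V(\theta,m)+O(\e^{3/2}).\label{eq:m}
\end{align}
Moreover, for $\Y=\Y(m(\theta))$ and $\omega=\partial\Y/\partial m_\sigma$,
\begin{equation}\label{eq:res}
\Big\|\frac{\mathrm d\Y}{\mathrm d\theta}-\Ll_{\Y}\Y\Big\|+\|\dot\omega-\Ll_{2\Y}\omega\|\lesssim\e,\qquad|\mm(\Y)-m|+|\mm(\omega)-\ee_\sigma|\lesssim\eta\ell .
\end{equation}
\end{lemma}

\begin{proof}
Let $x$ and $y$ lie in the cores of $s$ and $s'$. Then $K_*(x,y)=K_*(s,s')$. If this is not zero, then $s+s'$ is a site by \eqref{eq:adm}, and $x+y$ lies in its core. Such pairs do not contribute to $Q(g;\zeta_\theta)$. In \eqref{eq:test} they give exactly the quadratic terms of \eqref{eq:c}--\eqref{eq:p}, with $c$ and $p$ replaced by the integrals over the cores. The error made in this replacement, and the remaining pairs in the support of $K_*$, are bounded at the site $s$ by the integral of $C\varrho^2$ over sizes comparable with $s$.

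The kernel $K_a$ contributes
\[
-\la g,\alpha\vp\ra+\iint K_a(x,y)\big(\vp(x+y)-\vp(y)\big)g(\mathrm dx)g(\mathrm dy).
\]
Since $x\le3\eta y$, the double integral is $O(\eta\ell^2g([s/2,2s]))$. By \eqref{eq:b4}, replacing $\alpha(x)$ with $\alpha(s)$ costs $\int_{[s/2,2s]}\varrho\de g$ in \eqref{eq:c}, and $\int_{[s/2,2s]}\varrho^2\de g$ in \eqref{eq:p}. The kernel $K_2$ contributes $O(\eta^4\ell^4)$, both uniformly in $s$ and in the norm $\|\cdot\|$.

The same splitting, with $|\Delta\zeta_\theta|\lesssim\min\{x,y\}$, gives $|Q(g;\zeta_\theta)|\lesssim\eta\ell^2$, and hence the bound on $\beta$. The last term of \eqref{eq:test} is then $O(\eta\ell^4)$ in both senses. Now \eqref{eq:c}--\eqref{eq:p} follow from \eqref{eq:b1}--\eqref{eq:b2}.

In $\frac{\mathrm d}{\mathrm d\theta}\mm(c)$ the doubling terms cancel, and the absorption contributes $\sum s\alpha(s)c_s\lesssim\eta\ell^2$. Since $\mm(\mathscr C(c))=V(\theta,m)+O(\|u\|+\eta\ell)$, we obtain \eqref{eq:m}.

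For fixed $m$ and $\alpha=0$, the sequence $Y(s/m_\sigma)$ is an exact solution, by \eqref{eq:Y}. The factor $s/(s+\eta)$ and the absorption produce errors of norm $O(\eta^{1-b}\ell^2)$, and the variation of $m$ produces $O(\e)$. The same holds after differentiation in $m_\sigma$. This proves \eqref{eq:res}.
\end{proof}

\section{The linearized problem}\label{sect:linear}

Let $g_1(\theta),g_2(\theta)\in\W_\theta$ be two solutions on $[0,\Theta]$, possibly equal. We put $h=g_1-g_2$. The prefix $\delta$ denotes the difference of a quantity for the two solutions, and a bar denotes its average. The operator $\Ll_r$ is built with $\bar\alpha$.

The first result says that $\Ll_r$ contracts everything except the total in each class.

\begin{theorem}\label{thm:lattice}
There is $\nu>0$ with the following property for small $\eta$. Let $r$ be one of $\bar c$, $2\bar c$, $\bar c+\Y(m_1)$, and let $\dot u=\Ll_ru+F$. Then $\frac{\mathrm d}{\mathrm d\theta}\mm(u)=\mm(F)+O(\eta^b\|u\|)$ and
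\begin{equation}\label{eq:lattice}
\|u(\theta)\|\lesssim e^{-\nu\theta}\|u(0)\|+|\mm(u(\theta))|+\int_0^\theta e^{-\nu(\theta-\theta')}\big(\|F\|+\eta^b\|u\|\big)\de\theta' .
\end{equation}
\end{theorem}

The second result controls the part of $h$ which is not seen by $c$ and $p$. We set
\[
|\vp|_w=\max_{j\le2}\,\sup_x\frac{x^j|\vp^{(j)}(x)|}{w(x)},
\]
and we define $|\vp|_v$ in the same way. We call $\vp$ \emph{flat} if $\vp=\vp'=0$ on $\Gamma_\theta$. Let
\[
R(h)=\sup\{\la h,\vp\ra:\ \vp\text{ flat},\ |\vp|_v\le1\},\qquad\|h\|=\|\delta c\|+\|\delta p\|+R(h).
\]
By (W3), $R(h)\lesssim\eta$. Any $\vp$ becomes flat after subtracting
\[
\vp^\sharp=\sum_s\big(\vp(s)+(x-s)\vp'(s)\big)\psi_s .
\]
Therefore
\begin{equation}\label{eq:dual}
\la h,\vp\ra=\sum_s\big(\vp(s)\,\delta c_s+s\vp'(s)\,\delta p_s\big)+O\big(|\vp|_vR(h)\big),\qquad|\la h,\vp\ra|\lesssim|\vp|_w\|h\| .
\end{equation}

\begin{theorem}\label{thm:diff}
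For small $\eta$, and with a possibly smaller $\nu$, we have $|\delta\beta|\lesssim\e^6\|h\|+\ell^2R(h)$ and
\begin{align}
\tfrac{\mathrm d}{\mathrm d\theta}\delta c&=\Ll_{2\bar c}\,\delta c+\e D\mathscr C(\bar c)\delta c-s\bar\alpha'(s)\,\delta p+F,\label{eq:dc}\\
\tfrac{\mathrm d}{\mathrm d\theta}\delta p&=\Ll_{\bar c}\,\delta p+\e\mathscr B(\bar c)\delta p+F^*,\label{eq:dp}
\end{align}
where $\|F\|+\|F^*\|\lesssim\e^5\|h\|+\ell^4R(h)$. Furthermore
\begin{equation}\label{eq:R}
R(h(\theta))\lesssim e^{-\nu\theta}R(h(0))+\e^5\sup_{[0,\theta]}\|h\| .
\end{equation}
\end{theorem}

Both theorems are proved in Appendix~\ref{sect:app}.

\section{The attractor}\label{sect:main}

\subsection{The main result}

\begin{theorem}\label{thm:main}
Let $\M$ be a compact connected smooth submanifold, without boundary, of a Euclidean space. Let $X$ be a smooth vector field on $\M$, and let $\lambda>0$. There are $N\in\N$ and a nonempty open set of strictly positive functions $k\in C^2([0,\frac14])$ such that, for the kernel \eqref{eq:K}, the semiflow $S_\tau$ has a compact invariant set $\A\subset\mathcal P$ with the following properties.
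\begin{itemize}
\item[(i)] $\A$ attracts uniformly an open neighbourhood $\mathcal V$ of itself in $\mathcal P$. For every $g\in\mathcal V$ there is $g^*\in\A$ such that $\dist(S_\tau g,S_\tau g^*)\to0$ as $\tau\to\infty$.
\item[(ii)] The flow on $\A$ has a compact global cross-section $\A_0$, with a continuous first return time which is within $\lambda$ of $\ln2$. A homeomorphism $\Pi\colon\A_0\to\M$ conjugates the first return map to a homeomorphism $\Psi$ of $\M$.
\item[(iii)] For $n=0,\dots,N$, both the supremum norm and the Lipschitz constant of $\Psi^n-e^{(n/N)X}$ are at most $\lambda$.
\end{itemize}
\end{theorem}

Thus $\A$ is the mapping torus of $\Psi$, a topological manifold of dimension $\dim\M+1$. It contains no fixed point, so no solution starting in $\mathcal V$ converges to a self-similar profile. When $\M$ is a point we obtain an asymptotically stable periodic solution with peaks.

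Since the set of kernels is open, $k$ can be a polynomial with rational coefficients. Since $\mathcal V$ is open, it contains measures supported on finitely many rational points. After a dilation these are data for the discrete coagulation equation.

\begin{corollary}\label{cor:chaos}
For a nonempty open set of kernels \eqref{eq:K}, the rescaled equation has an attractor as in Theorem~\ref{thm:main} with positive topological entropy. Its return map has sensitive dependence on the initial datum at every point.
\end{corollary}

\begin{proof}
Let $X$ generate the geodesic flow of a compact hyperbolic surface. Speed it up so that $e^X$ maps a field of unstable cones strictly into itself, and expands the vectors in these cones by a factor of at least $3$. If $\lambda$ is small, (iii) gives $\rho>0$ with the following property. If two points are at distance at most $\rho$, and their chord (in normal coordinates) lies in the cone, then their images under $\Psi^N$ have a chord in the cone which is at least twice as long.

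Through every point passes a short unstable arc of $X$, and all its chords lie in the cones. Any two points of this arc are eventually separated by $\rho$. Moreover, the arc contains at least $C^{-1}2^n$ points which are pairwise separated by $\rho$ within $n$ iterations of $\Psi^N$. Hence the entropy of $\Psi^N$ is at least $\ln2$. The flow on $\A$ is a suspension of $\Psi$ under a continuous positive function, so its entropy is positive too.
\end{proof}

\subsection{Strategy of the proof}
We take the network of Proposition~\ref{prop:net}, the kernels $\mathcal K_\eta$, and $N=\lfloor1/(\e\ln2)\rfloor$. Three time scales appear. The shape of each family and the width of its peaks relax in times of order one. The masses $m$ and the relative positions $\mm(p)$ of the families move in times of order $1/\e$, following $V$ and $G$. All the other effects are smaller than $\e$ by a power of $\eta$.

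We first show that solutions starting in $\U$ return to $\U$. We then estimate the difference of two such solutions. A cone argument shows that the attractor projects injectively to $\M$, and a degree argument shows that it projects onto $\M$. Below, $o(1)$ may depend on a fixed horizon $T$ of the slow time $\e\theta$, while the constants in $\lesssim$ do not.

\subsection{Invariance}

\begin{lemma}\label{lem:dip}
In the setting of Section~\ref{sect:linear}, assume that $\|\bar c-\Y(m_1)\|=o(1)$ on $[0,\Theta]$. Let $\dot p=\Ll_{\bar c}p+\e\mathscr B(\bar c)p+F$ with $\sum sp_s=0$. Put $P=\mm(p)$ and $p^\perp_s=p_s-P_\sigma\Y_s(m_1)/m_{1,\sigma}$. Then
\begin{align}
\|p^\perp(\theta)\|&\lesssim e^{-\nu\theta}\|p(0)\|+o(1)\sup\|p\|+\int_0^\theta e^{-\nu(\theta-\theta')}\|F\|\de\theta',\label{eq:pperp}\\
\|p(\theta)\|&\lesssim\big(e^{-3\mu\e\theta}+o(1)\big)\|p(0)\|+\int_0^\Theta\|F\|\de\theta' .\label{eq:pdecay}
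\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:res}, the sequence $\Y_s/m_{1,\sigma}$ solves the equation with operator $\Ll_{\bar c}$ up to an error $o(1)$, and its totals are $1+o(1)$. Also $|\dot P|\lesssim\e\|p\|+\|F\|$. So \eqref{eq:pperp} is \eqref{eq:lattice} applied to $p^\perp$. By the definition of $G$,
\[
\dot P=\e G(\theta,m_1)P+O(\e\|p^\perp\|+\|F\|)+o(\e)\|p\| .
\]
We now average. Let $\tilde G$ be a periodic primitive in $\theta$ of $G(\theta,m)-G(m)$, with zero column sums. The vector $P-\e\tilde G(\theta,m_1)P$ has zero sum. Since $|\dot m_1|\lesssim\e$, it satisfies the same equation with $G(m_1)$ in place of $G(\theta,m_1)$. Proposition~\ref{prop:net}(c), Duhamel's formula and \eqref{eq:pperp} give \eqref{eq:pdecay} with an extra term $o(1)\sup\|p\|$. This term is absorbed by taking the supremum.
\end{proof}

\begin{proposition}\label{prop:inv}
Let $T$ be a sufficiently large integer, and let $\eta$ be small. If $g(0)\in\U$, then
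\begin{equation}\label{eq:aver}
g(\theta)\in\W_\theta\quad\text{and}\quad m(\theta)=\Phi_{\e\theta}(m(0))+o(1)\qquad\text{for }0\le\theta\le2T/\e .
\end{equation}
For $TN\le n\le2TN$, the measure $g(n\ln2)$ belongs to $\U$ and satisfies all the defining inequalities strictly.
\end{proposition}

\begin{proof}
All our estimates remain valid if the constants in (W1)--(W4) are slightly relaxed. By the usual continuity argument, it is enough to assume (W1)--(W4) on an interval and to improve them there.

\step{Step 1: moments.} By \eqref{eq:b3}, the inequality \eqref{eq:small} is available. For $\vp=1$ its last term is $O(\ell)$, by \eqref{eq:b1}. For $\vp=\eta^{3/2}/(\eta^{3/2}+x)$ it is $O(\eta^{1/2}\ell^2)$. Together with \eqref{eq:large} and $\sup K\le A+1$, this improves (W1).

\step{Step 2: barriers.} If $c_s=3$, then \eqref{eq:c} gives $\dot c_s\le3-9+\frac92+o(1)<0$.

The lower barrier is $2-B_s$, where $B_s=\frac14+(C_1\eta/s)^{1/2}$ and $\dot B_s=\frac12(B_s-\frac14)$. At $s=s_0$ we have $c_s\ge\frac{15}8-o(1)$ by (W4), so the sites enter the region $s\le s_0$ above the barrier. Suppose that $c_s=2-B_s$, which implies $B_s\le2$. Since $c_{s/2}\ge(2-\sqrt2B_s)_+$,
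\[
c_s-c_s^2+\tfrac12c_{s/2}^2\ge\begin{cases}(3-2\sqrt2)B_s&B_s\le\sqrt2,\\0&\sqrt2\le B_s\le2.\end{cases}
\]
By \eqref{eq:b4} and $C_1=48A$, we have $\alpha(s)c_s\le\frac18(B_s-\frac14)^2\le\frac14(B_s-\frac14)$. In both cases $\dot c_s+\dot B_s$ is bounded below by a positive constant minus $o(1)$. This improves (W2).

\step{Step 3: variance.} By \eqref{eq:weights} and \eqref{eq:b3},
\begin{equation}\label{eq:Om1}
\partial_\theta\Omega+\Omega-x\Omega'-\alpha\Omega=\sum_s\big(v(s)-sv'(s)-\alpha(x)v(s)\big)\Omega_\sigma(x/s)\le-b\,\Omega .
\end{equation}
The remaining part of $K_a$, the kernel $K_2$ and the terms containing $\beta$ contribute to $\dot Z$ at most
\[
C\eta\ell^2\la g,v(\varrho+\eta)\ra+o(1)Z+C\eta^2\le C\eta^{3/2-b}\ell^2+o(1)Z .
\]
On the support of $K_*$ we have $|\Delta\Omega|\lesssim v(x)(\varrho(x)^2+\varrho(y)^2)$. So $\e K_1$ contributes $O(\e)Z$.

Consider finally $K_0$. If $K_0(x,y)\neq0$ and one of $x,y$ is in the core of $s$, then both are in its $30\delta_0$-zone. Since $v(2s)\le4v(s)$,
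\[
\Delta\Omega(x,y)\le\tfrac12v(2s)(x/s-1)(y/s-1).
\]
The pairs with both points in a core thus give at most $C\sum v(s)p_s^2+o(1)Z$. If one of the points, say $x$, is outside the cores, then $\Delta\Omega\lesssim v(x)\varrho(x)^2\varrho(y)$. By \eqref{eq:b2} such pairs give $o(1)Z$. Using $v\lesssim\eta^{b-1}w^2$ we conclude that
\[
\dot Z\le-\tfrac b2Z+C\eta^{b-1}\|p\|^2+C\eta^{3/2-b}\ell^2\le-\tfrac b2Z+C\eta^{1+3b/4}.
\]
This improves (W3).

\step{Step 4: masses, shapes and positions.} Averaging \eqref{eq:m} as in Lemma~\ref{lem:dip} gives the formula for $m$ in \eqref{eq:aver}. Hence $m$ stays in the interior of $\Oo$, and it lies in the interior of $\Oo_0$ for $\e\theta\ge T-1$ if $T$ is large.

By \eqref{eq:c} and \eqref{eq:res} we have $\dot u=\Ll_{c+\Y}u+O(\e)$ and $\mm(u)=O(\eta\ell)$. Theorem~\ref{thm:lattice} gives $\|u(\theta)\|\lesssim e^{-\nu\theta}\e^{3/4}+\e$. Finally, \eqref{eq:p} and \eqref{eq:pdecay} give
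\[
\|p(\theta)\|\lesssim\big(e^{-3\mu\e\theta}+o(1)\big)\eta^{1-b/9}+T\ell^4\eta^{1-b/10}.
\]
These bounds improve (W4). For large $T$ they also give the return to $\U$.
\end{proof}

Let $\T$ be the map $g(0)\mapsto g(\ln2)$. By iteration, every solution starting in $\U$ stays in $\W_\theta$ for all $\theta\ge0$, and $\T^n\U\subset\U$ for all $n\ge TN$. These maps are continuous.

\subsection{The difference of two solutions}
We measure differences by
\[
\|h\|_\perp=\|\delta u\|+\|\delta p\|+\e^{-1}R(h),\qquad\|h\|_*=|\delta m|+\|h\|_\perp .
\]
For any two elements of $\U$ we have $\|h\|_\perp=o(1)$. If $\|h\|_*=0$, then $h=0$ by \eqref{eq:dual}.

\begin{proposition}\label{prop:diff}
Let $g_1(0),g_2(0)\in\U$ with $|\delta m(0)|\le\rho$. For $0\le\theta\le T/\e$ we have $\|h(\theta)\|\le C_T\|h(0)\|_*$ and
\begin{equation}\label{eq:dm}
\delta m(\theta)=D\Phi_{\e\theta}(m_1(0))\,\delta m(0)+o(1)\|h(0)\|_* .
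\end{equation}
At $\theta=TN\ln2$,
\begin{equation}\label{eq:perp}
\|h(\theta)\|_\perp\le Ce^{-3\mu T}\|h(0)\|_\perp+o(1)\|h(0)\|_* .
\end{equation}
Here $o(1)\to0$ as $(\eta,\rho)\to0$, and $C$ does not depend on $T$.
\end{proposition}

\begin{proof}
By \eqref{eq:aver}, $\|\bar c-\Y(m_1)\|=o(1)$ on the whole interval. Let $\Xi=\|h(0)\|_*+\sup\|h\|$. By \eqref{eq:R},
\[
R(h(\theta))\lesssim(\e e^{-\nu\theta}+\e^5)\,\Xi .
\]
So both the supremum and the time integral of $\|F\|+\|F^*\|$ are $o(\Xi)$. Lemma~\ref{lem:dip}, applied to \eqref{eq:dp}, gives
\[
\|\delta p(\theta)\|\lesssim e^{-3\mu\e\theta}\|\delta p(0)\|+o(\Xi).
\]
By \eqref{eq:b4} we have $\|s\bar\alpha'\Y\|\lesssim\eta^{1-b}$. Hence \eqref{eq:pperp} and \eqref{eq:b4} yield
\[
\|s\bar\alpha'\delta p\|\lesssim(e^{-\nu\theta}+o(1))\,\Xi,\qquad|\mm(s\bar\alpha'\delta p)|\lesssim\eta^b\,\Xi .
\]

We now repeat the proof of Lemma~\ref{lem:dip} for \eqref{eq:dc}. This time the approximate solution is $\partial\Y/\partial m_\sigma$, by \eqref{eq:res}. The function $x(1-\sum\psi_s)$ is flat and both solutions have unit mass, so $\delta m-\mm(\delta c)=O(R(h))$. Theorem~\ref{thm:lattice} gives
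\[
\|\delta c-D\Y(m_1)\delta m\|\lesssim(e^{-\nu\theta/2}+o(1))\,\Xi ,
\]
and the same bound holds for $\|\delta u\|$. Taking totals in \eqref{eq:dc}, we find
\[
\tfrac{\mathrm d}{\mathrm d\theta}\delta m=\e D_mV(\theta,m_1)\,\delta m
\]
up to an error whose absolute value has time integral $o(\Xi)$. Averaging and \eqref{eq:aver} give \eqref{eq:dm} with the error $o(\Xi)$. Altogether $\Xi\le C_T\|h(0)\|_*+o(\Xi)$, and all the assertions follow.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We choose the network so that $\|e^{t\iota^*V}-e^{tX}\|_{\rm Lip}\le\lambda/2$ for $t\in[0,1]$.

\step{Step 1: the attractor.} We apply \eqref{eq:large}, and \eqref{eq:small} with $\vp=x_0/(x_0+x)$, to a solution starting in $\U$. This gives
\[
\la g,\vp_R\ra\lesssim e^{-\tau}+R^{-1},\qquad\Big\la g,\frac{x_0}{x_0+x}\Big\ra\le\ell^2\Big(e^{-\tau}+\frac{3x_0}\eta\Big).
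\]
So every sequence $S_{\tau_n}g_n$ with $g_n\in\U$ and $\tau_n\to\infty$ is precompact in $\mathcal P$. The set
\[
\A_0=\bigcap_n\overline{\bigcup_{j\ge n}\T^j\U}\subset\U
\]
is therefore compact, attracts $\U$ under $\T$, and satisfies $\T\A_0=\A_0$. It is nonempty because $\U$ is, as we shall see in Step~3.

Let $\A$ be the union of the orbits through $\A_0$. By Lemma~\ref{lem:basic}, $\T$ is the first return map to $\A_0$. The return time is $\int_0^{\ln2}(1+\beta)\de\theta=\ln2+o(1)$. By backward uniqueness $\T$ is a homeomorphism of $\A_0$.

On $\A_0$ the inequalities defining $\U$ are strict, and the flow crosses $\{\la g,\zeta_0\ra=0\}$ transversally. Hence all the solutions starting in some neighbourhood $\mathcal V$ of $\A$ enter $\U$ within a bounded time. So $\A$ attracts $\mathcal V$ uniformly.

The formula \eqref{eq:aver} holds for every fixed horizon. Thus there is $n_0$, depending on $\eta$, such that $m$ is within $o(1)$ of $\M'$ on the forward invariant set $\U'=\bigcup_{n\ge n_0}\T^n\U\supset\A_0$. On $\U'$ we define $\Pi=\iota^{-1}\circ\pi\circ m$, where $\pi$ is the nearest point projection onto $\M'$.

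\step{Step 2: injectivity.} For a pair in $\U'$, split $\delta m=\delta m^c+\delta m^s$ according to $T\M'\oplus E^s$ at $\pi(m_1)$. Put
\[
a=|\delta m^c|,\qquad e=|\delta m^s|+\|h\|_\perp .
\]
Let $\mathcal F=\T^{TN}$, and denote by a prime the values for the image pair. If $|\delta m|\le\rho$, Propositions~\ref{prop:net}(b) and~\ref{prop:diff} give
\[
a'\ge C^{-1}e^{-\mu T}a-o(1)(a+e),\qquad e'\le Ce^{-3\mu T}e+o(1)(a+e).
\]
We fix $T$ so large that $C^2e^{-2\mu T}\le\frac14$. Given a small $\lambda_1>0$, we call a pair \emph{horizontal} if $e\le\lambda_1a$, and \emph{vertical} otherwise. For small $\rho$ and $\eta$, the image of a horizontal pair is horizontal, and a vertical pair satisfies $e'\le e/2$.

We now fix $\rho$ and let $\eta\to0$. Both masses are within $o(1)$ of the $C^2$ manifold $\M'$, so $e\lesssim\rho(a+e)+o(1)$. If $\rho\ll\lambda_1$, every vertical pair with $|\delta m|\le\rho$ therefore has $a+e=o(1)$. By \eqref{eq:aver} there is also $\rho'\in(0,\rho)$, independent of $\eta$, such that $|\delta m'|\le\rho'$ implies $|\delta m|\le\rho$. A backward induction now shows:
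\begin{equation}\label{eq:back}
\parbox{0.82\textwidth}{if the image under $\mathcal F^n$ of a pair in $\U'$ is vertical with $|\delta m|\le\rho'$, then its images under $\mathcal F^j$, $0\le j\le n$, are vertical and satisfy $\|h\|_*\le2^{-j}o(1)$.}
\end{equation}
Pairs in $\A_0$ have preimages of every order. Hence every pair in $\A_0$ with $|\delta m|\le\rho'$ is horizontal. For a horizontal pair with $|\delta m|\le\rho'$,
\begin{equation}\label{eq:hor}
\|h\|_*\lesssim a,\qquad\pi(m_1)-\pi(m_2)=\delta m^c+O\big(\lambda_1+\rho+o(1)\big)\,a .
\end{equation}
If $\Pi g_1=\Pi g_2$ on $\A_0$, then $|\delta m|=o(1)$, so $a=0$ and $g_1=g_2$.

\step{Step 3: surjectivity.} For $q\in\M$ let $g_q$ be the multiple of $\sum_{s\in\Gamma}\Y_s(\iota q)\delta_s$ which has unit mass. It depends continuously on $q$. It has $p=0$, $Z=0$ and $\|u\|+|m-\iota q|\lesssim\eta\ell$, and it satisfies (W1)--(W2) by the choice of $A$ and $s_0$. So $g_q\in\U$.

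By \eqref{eq:aver}, the masses of $\T^ng_q$ stay within $o(1)$ of $\M'$ for all $n\geq0$. The maps $q\mapsto\iota^{-1}\pi\,m(\T^ng_q)$ are continuous. The first is uniformly close to the identity, and each is uniformly close to the previous one. They are therefore all homotopic to the identity, have degree one modulo two, and are onto. Letting $n\to\infty$ we obtain $\Pi\A_0=\M$. A continuous bijection between compact spaces is a homeomorphism, so (ii) holds with $\Psi=\Pi\,\T\,\Pi^{-1}$.

\step{Step 4: the return map.} By \eqref{eq:aver}, $\Psi^n-e^{(n/N)\iota^*V}=o(1)$ uniformly for $n\le N$. This also controls the difference quotients of this map for pairs of points whose distance is bounded below independently of $\eta$. For nearby pairs, \eqref{eq:dm} and \eqref{eq:hor} show that these quotients are $O(\lambda_1+\rho+o(1))$. Choosing $\lambda_1$, $\rho$ and $\eta$ small, in this order, we obtain (iii).

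\step{Step 5: asymptotic phase.} It is enough to consider $g\in\U'$. Choose $g_n^*\in\A_0$ with $\Pi\mathcal F^ng_n^*=\Pi\mathcal F^ng$. By \eqref{eq:hor}, these two images either coincide or form a vertical pair. In the first case there is nothing to prove. Otherwise \eqref{eq:back} applies for every $n$.

Let $g^*$ be a limit point of $g^*_n$. Since $\|\cdot\|_*$ is lower semicontinuous, $\|\mathcal F^jg-\mathcal F^jg^*\|_*\le2^{-j}o(1)$ for all $j$. By Proposition~\ref{prop:diff} and Theorem~\ref{thm:diff}, $\|h(\theta)\|$ and $|\delta\beta(\theta)|$ then decay exponentially. So the difference of the two times $\tau(\theta)$ has a limit, and we shift $g^*$ along its orbit by this limit. Both orbits are precompact, so their distance in $\mathcal P$ tends to zero. This completes the proof of (i).
\end{proof}

\appendix
\section{Proof of the results on the linearized problem}\label{sect:app}

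In this appendix we write $\alpha$ for $\bar\alpha$. The bounds of Lemma~\ref{lem:basic} hold for $\bar g$ as well.

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
The classes are not coupled, so we fix one of them. The quantities $su_s$ are transferred from $s$ to $2s$ at rate $r_s$, and they are lost at rate $\alpha(s)$. By \eqref{eq:b4} the total loss is at most $C\eta\sum|u_s|\lesssim\eta^b\|u\|$, which proves the first assertion.

We put the lost amount back at the site which lies in $[1,2)$. This changes $F$ by $O(\eta^b\|u\|)$, and we call the new source $\tilde F$. The resulting equation is the forward equation of a Markov process. The process follows $\dot x=-x$, jumps to $2x$ at rate $r$, and jumps to the site in $[1,2)$ at rate $\alpha$. The norm $\|u\|$ is the total variation norm with the weight
\[
W=w/x=W_1+x,\qquad W_1=\max\{\eta,x\}^{1-b}/x .
\]

We have $xr\lesssim1$ and $\alpha\lesssim\eta^bW_1$. The generator applied to $W$ is therefore at most $(\chi+C\eta^b)W_1-x+C$, where by Lemma~\ref{lem:basic}
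\[
\chi\le\begin{cases}1-\alpha\le-3&x<\eta,\\ b-\alpha_0\le-b&\eta<x\le16C_1\eta,\\ b-\frac32(1-2^{-b})<0&16C_1\eta<x\le s_0,\\ b&x>s_0.\end{cases}
\]
The third line uses $b\le1/20$. Since $W_1$ is bounded for $x>s_0$, the generator applied to $W$ is at most $-W/C+C$.

On each compact range of sizes, $r$ is bounded above and below and $\alpha=o(1)$. So, from any point of a given sublevel set of $W$, the process is at one and the same site after time $\ln2$ with a probability which is bounded below.

By Harris' theorem in the form of \cite{HM}, these drift and minorization conditions imply that the transition operator over time $\ln2$ strictly contracts zero-sum measures, in a norm equivalent to $\|\cdot\|$. The norm and the contraction factor depend only on the constants in the two conditions. The estimate can therefore be iterated for our time-dependent rates, uniformly in $\eta$.

Let $\omega$ be the law of the process started in $[1,2)$, written in the variables $u$. Its norm stays bounded. The sequence $u-\mm(u)\omega$ has zero total and solves the equation with source $\tilde F-\mm(\tilde F)\omega$. Duhamel's formula gives \eqref{eq:lattice}.
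\end{proof}

We turn to Theorem~\ref{thm:diff}. We have $Q(g_1;\vp)-Q(g_2;\vp)=\la h,\mathscr K\vp\ra$, where $\mathscr K\vp(x)=\int K\Delta\vp\,\bar g(\mathrm dy)$. With $\tilde K(x,y)=K_*(x,y)+K_a(y,x)$ we split $\mathscr K=\mathscr G+\mathscr J$, where
\begin{align*}
\mathscr G\vp(x)&=\int\tilde K(x,y)\big(\vp(x+y)-\vp(x)\big)\bar g(\mathrm dy)-\alpha(x)\vp(x),\\
\mathscr J\vp(x)&=\int\Big[-\tilde K(x,y)\vp(y)+K_a(x,y)\big(\vp(x+y)-\vp(y)\big)+K_2\Delta\vp\Big]\bar g(\mathrm dy).
\end{align*}
On the support of $\tilde K$ we have $y\lesssim x$. By the \emph{jet} of $\vp$ at $s$ we mean the pair $(\vp(s),s\vp'(s))$.

\begin{lemma}\label{lem:op}
\begin{itemize}
\item[(a)] $|\mathscr K\vp|_w+|\mathscr J\vp|_w\lesssim\ell^2|\vp|_w$.
\item[(b)] If $|\vp|_v\le1$, the jet of $\mathscr G\vp$ at $s$ equals, up to $O(\eta^{3b/4}w(s))$, that of
\[
x\mapsto\sum_{s'}K_*(s,s')\,\bar c_{s'}\big(\vp(x+s')-\vp(x)\big)-\alpha(x)\vp(x).
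\]
\item[(c)] If $|\vp|_w\le1$, the jet of $\mathscr J\vp$ at $s$ equals, up to $O(\eta^{3b/4}w(s))$, that of the constant $-\sum_{s'}K_*(s,s')\,\bar c_{s'}\vp(s')$.
\item[(d)] If $\vp$ is flat and $|\vp|_v\le1$, then $|\mathscr J\vp|_w\lesssim\eta^{3b/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
Every part of the kernel is bounded together with its first two derivatives $x\partial_x$. For $K_2$ the bound is $C\eta^4$, which makes $K_2$ negligible in (c) and (d).

(a) Let $|\vp|_w\le1$ and $j\le2$. For $y\lesssim x$ we have $x^j|\partial_x^j\Delta\vp|\lesssim w(x)$. For $y\ge x$ we have
\[
x^j\big|\partial_x^j\big(\vp(x+y)-\vp(y)\big)\big|\lesssim\frac xy\,w(y)\lesssim w(x)(1+y).
\]
It remains to integrate, using $M_0\le\ell^2$.

(b) For $x$ near $s$ and $y$ in the core of $s'$ we have $K_*(x,y)=K_*(s,s')$. Replacing $y$ with $s'$ changes the jet of the integrand by $O(v(s)\varrho(y))$. The same bound covers the points $y$ outside the cores. Here $y$ is comparable with $s$, so \eqref{eq:b2} gives the required error. The term with $K_a(y,x)$ has a jet of size $O(\eta\ell^2v(s))$, because $y\le3\eta x$.

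(c) The term with $K_*$ is treated as in (b). The term with $K_a(x,y)$ is $O(\eta\la\bar g,w\ra)=O(\eta^bw(s))$. The term with $K_a(y,x)$ is bounded by $C\int_{y\le3\eta s}w\de\bar g$. For $s\le\eta^{1/2}$ this is $O(\eta^{1/3}w(s))$, by the last condition in (W1). For $s\ge\eta^{1/2}$ it is at most $C\ell^2w(3\eta s)\lesssim\eta^{1/3}w(s)$.

(d) Now $|\vp|\lesssim v\varrho^2$ and $x|\vp'|\lesssim v\varrho$. The first term of $\mathscr J\vp$ and its derivatives $x^j\partial_x^j$ are $O(\bar Z)=O(\eta^{3b/2}w)$. For the second term we obtain $C\eta\la\bar g,v(\varrho+\eta)\ra\lesssim\eta^{1/2}w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
\step{Step 1: the equations for $\delta c$ and $\delta p$.} On $\Gamma_\theta$ we have $\zeta_\theta=0$ and $\zeta_\theta'=1$. By Lemma~\ref{lem:op}(b),(c) and $s\alpha(s)\lesssim\eta$, the jets of $\mathscr K\zeta_\theta$ are $O(\eta^{3b/4}w)$. So \eqref{eq:dual} and Lemma~\ref{lem:op}(a) give
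\[
|\la h,\mathscr K\zeta_\theta\ra|\lesssim\eta^{3b/4}\|h\|+\ell^2R(h).
\]
With \eqref{eq:beta} this yields the bound on $\delta\beta$.

Next we take the difference of \eqref{eq:test} for the two solutions. To estimate the errors in the norm $\|\cdot\|$, we use the test functions $\sum_s\pm w(s)\psi_s$ and $\sum_s\pm w(s)(x/s-1)\psi_s$, which have $|\vp|_w+|x\vp'|_w\lesssim1$. By \eqref{eq:dual}, the jets in Lemma~\ref{lem:op}(b),(c) produce exactly the explicit terms in \eqref{eq:dc}--\eqref{eq:dp}. The error is $O(\eta^{3b/4}\|h\|+\ell^2R(h))$. The terms containing $\beta$ add $O(\ell^2|\bar\beta|\|h\|+\ell^2|\delta\beta|)$. This gives the bounds on $F$ and $F^*$.

\step{Step 2: the dual problem.} Fix a time $\theta_1$ and a function $\vp_1$, flat at that time, with $|\vp_1|_v\le1$. We solve backwards
\[
\mathscr D\vp:=\partial_\theta\vp+(1+\bar\beta)\big(\vp-x\vp'+\mathscr G\vp\big)=0,\qquad\vp(\theta_1)=\vp_1 .
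\]
Along the characteristics this is a linear differential equation with bounded coefficients for the norm $|\cdot|_v$. It obeys the comparison principle, because $\tilde K\ge0$. We write $t=\theta_1-\theta$ and $[\vp]_j=\sup x^j|\vp^{(j)}|/v$.

We have $\mathscr Dv\le Cv$. We also claim that $\mathscr D\Omega\le-\frac b2\Omega+o(1)v$. Indeed, if $y$ is in the core of $s$ and $K_0(x,y)\ne0$, then
\[
\Omega(x+y)\le\Omega(x+s)+Cv(x)\varrho(y)\le\Omega(x)+Cv(x)\varrho(y).
\]
The bound $\Omega(x+y)\le\Omega(x)+Cv(x)\varrho(y)$ is trivial for $y\lesssim x$ outside the cores. The other parts of $\tilde K$ and the terms containing $\bar\beta$ contribute $o(1)v$. The claim now follows from \eqref{eq:Om1} and \eqref{eq:b2}. Since $|\vp_1|\lesssim\Omega$, comparison gives
\[
[\vp]_0\lesssim e^{-bt/2}+o(1)e^{Ct}.
\]

We differentiate the equation twice. By \eqref{eq:b1} we have $\int x^j|\partial_x^j\tilde K|\,\bar g(\mathrm dy)\lesssim1$ for $j=1,2$. Using also \eqref{eq:b4}, we find
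\[
\partial_\theta\vp''+(1+\bar\beta)\big(-1-x\partial_x+\mathscr G\big)\vp''=O\big([\vp]_0+[\vp]_1\big)\,v/x^2 .
\]
The function $v/x^2$ is nonincreasing. So, by \eqref{eq:weights} and \eqref{eq:b3}, the operator on the left maps it to a function which is at most $-\frac b2v/x^2$. Hence
\[
[\vp]_2(t)\le e^{-bt/2}+C\int_0^te^{-b(t-t')/2}\big([\vp]_0+[\vp]_1\big)\de t' .
\]
We use the interpolation inequality $[\vp]_1\le\lambda_2[\vp]_2+C(\lambda_2)[\vp]_0$ with $\lambda_2$ small. Gr\"onwall's lemma then gives
\begin{equation}\label{eq:dualdecay}
|\vp|_v\lesssim e^{-bt/4}+o(1)e^{Ct}.
\end{equation}

\step{Step 3: the jets stay small.} Let $t\le t_1$, where $t_1$ is a constant to be chosen independently of $\eta$. By Lemma~\ref{lem:op}(b), the jets of $\vp$ at the moving sites solve a linear system with zero data at $t=0$ and with a source $O(\eta^{3b/4}w(s))$. The coefficients of this system are bounded, except for the diagonal damping $\alpha(s)$, which has the favourable sign. So the jets are $O(\eta^{3b/4}w(s))$. Therefore $\vp=\vp^\flat+\vp^\sharp$, where $\vp^\flat$ is flat and satisfies \eqref{eq:dualdecay}, and $|\vp^\sharp|_w\lesssim\eta^{3b/4}$.

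\step{Step 4: conclusion.} From \eqref{eq:resc},
\[
\frac{\mathrm d}{\mathrm d\theta}\la h,\vp\ra=(1+\bar\beta)\la h,\mathscr J\vp\ra+\frac{\delta\beta}2\sum_{i=1,2}\big(\la g_i,\vp-x\vp'\ra+Q(g_i;\vp)\big).
\]
By Lemma~\ref{lem:op}(a),(d) we have $|\mathscr J\vp|_w\lesssim\ell^2\eta^{3b/4}$. In the last sum, $\vp^\sharp$ contributes $O(\ell^2\eta^{3b/4})$. The function $\vp^\flat$ contributes $O(\ell^2\eta^{1/2-b})$, by the estimates used in Step~3 of the proof of Proposition~\ref{prop:inv}, which apply to any flat function. Since $|\delta\beta|\lesssim\ell^2\|h\|$, the right-hand side is $o(\e^5)\|h\|$.

We integrate in time and take the supremum over $\vp_1$. For $t\le t_1$ this gives
\[
R(h(\theta_1))\le C\big(e^{-bt/4}+o(1)\big)R(h(\theta_1-t))+\e^5\sup_{[\theta_1-t,\theta_1]}\|h\|,
\]
where $C$ does not depend on $t_1$. We choose $t_1$ such that $Ce^{-bt_1/4}\le\frac14$ and iterate. This proves \eqref{eq:R}.
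\end{proof}

\end{document}
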